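\documentclass[10pt,oneside]{amsart}
\usepackage{amssymb,amsmath,amsthm,hyperref}
\usepackage[text={6.3in,8.5in},centering,letterpaper]{geometry}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\C{{\mathbb C}}
\def\T{{\mathbb T}}
\def\cala{\mathcal{A}}
\def\calb{\mathcal{B}}
\def\calg{\mathcal{G}}
\def\calh{\mathcal{H}}
\def\call{\mathcal{L}}
\def\calm{\mathcal{M}}
\def\cals{\mathcal{S}}
\def\calz{\mathcal{Z}}
\def\s{\mathfrak{s}}
\def\cs{\mathbin{\#}}
\def\HFr{HF_{\rm red}}
\def\Spinc{{\rm Spin}^c}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}

\begin{document}
\title{L--spaces and rational homology cobordism}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The classes of Heegaard Floer L--spaces form a subgroup of the smooth rational homology cobordism group of three-manifolds. The corresponding subgroup of the $\Z_2$--homology cobordism group is known to be proper, but the involutive invariants that prove this are not preserved by rational cobordisms. We show that L--spaces do not generate the rational homology cobordism group, even when all integer homology spheres are added to them.

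More precisely, the quotient by these two families contains a free abelian group of infinite rank. Its generators can be taken to be Seifert fibered, or to bound topological rational balls. There are also classes in which every manifold has reduced Floer homology of rank as large as one likes. The obstruction compares the Fourier transform of the $d$--invariants with the sign of the Turaev torsion, and the invariance of that sign is proved by counting reducible flat connections.
\end{abstract}

\maketitle

\section{Introduction}

A basic problem about $\Theta_\Q$, the smooth rational homology cobordism group of rational homology three-spheres, is to decide which manifolds generate it. Lisca~\cite{Lisca} determined the subgroup generated by lens spaces. It was shown in~\cite{AL,ACP} that this subgroup meets the image of the integer homology cobordism group trivially. Golla and Larson~\cite{GL} found a class that contains no Seifert fibered space and no surgery on a knot.

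The L--spaces, that is, the rational homology spheres with vanishing reduced Heegaard Floer homology, form a far larger family than the lens spaces. The family is closed under connected sum and orientation reversal, so its classes form a subgroup of $\Theta_\Q$. Aceto, Celoria and Park~\cite{ACP} considered this subgroup and gave infinitely many irreducible L--spaces having infinite order modulo lens spaces. Whether the subgroup is proper appears to have remained open.

\begin{question}\label{question}
Does every class in $\Theta_\Q$ contain an L--space?
\end{question}

For $\Z_2$--homology cobordism the answer is no. Using involutive Floer homology~\cite{HM}, Hendricks, Hom and Lidman~\cite{HHL} found elements of infinite order modulo L--spaces in that setting. Their invariants require a spin structure on the cobordism, and they do not descend to $\Theta_\Q$: the Brieskorn sphere $\Sigma(2,3,7)$ has nontrivial involutive invariants, yet it bounds a rational ball~\cite{FS}. The $d$--invariants are preserved by rational cobordisms. The difficulty in using them is that an L--space in a given class could have arbitrarily large first homology.

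Our purpose is to answer Question~\ref{question} negatively, in a strong form. Let $\call \subset \Theta_\Q$ be the subgroup generated by all L--spaces together with all integer homology spheres. Let $U$ be the unknot, $T$ the left-handed trefoil, and $D$ the positive untwisted Whitehead double of the right-handed trefoil.

\begin{theorem}\label{thm:main}
Each of the following families is linearly independent in $\Theta_\Q/\call$.
\begin{enumerate}
\item The Seifert fibered spaces $S^3_p(T)$, for odd primes $p$.
\item The manifolds $X_p = S^3_p(D) \cs -S^3_p(U)$, for primes $p \ge 13$. Each of these bounds a topological rational homology ball.
\end{enumerate}
\end{theorem}

The proof gives a lower bound for the reduced Floer homology of every manifold in a class.

\begin{theorem}\label{thm:rank}
If $Y'$ is rationally homology cobordant to the connected sum of $n$ copies of $X_{13}$, then $\dim \HFr(Y',\s) \ge \sqrt{n}/52$ for some $\s \in \Spinc(Y')$.
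\end{theorem}

Nor are the examples special. Let $V_i(K)$ denote the concordance invariants of~\cite{Ras,NW}, and let $g_4(K)$ denote the smooth four-genus.

\begin{theorem}\label{thm:surgery}
If $K$ is algebraically slice and $V_0(K) > 0$, then $S^3_p(K) \notin \call$ for every prime $p > 2g_4(K)+1$.
\end{theorem}

Notice that $S^3_p(T)$ has the $d$--invariants of a lens space, and that $S^3_p(D)$ has the $d$--invariants of an L--space, namely $S^3_p(-T)$. The correction terms alone therefore cannot prove Theorem~\ref{thm:main}. For an L--space they also determine the Turaev torsion, by a theorem of Rustamov~\cite{Rus}. We show that the \emph{sign} of the torsion at a character is preserved by a suitable rational homology cobordism. In the examples, the torsion and the Fourier transform of $d$ have opposite signs.

Several ingredients come from earlier work. The method of comparing $d$--invariants along a metabolizer to exclude a cobordism to a manifold of unknown homology, with Whitehead doubles supplying topologically trivial examples, comes from~\cite{HLR,KL,Liv}. Miller Eismeier~\cite{ME} applied the Fourier transform of $d$ to integer homology cobordism. A relation between the phase of the torsion and eta invariants appears in~\cite{Farber}. The use of flat connections to control twisted signatures is due to Mati\'c~\cite{Matic} and Ruberman~\cite{Rub}; see also~\cite{HK}, where $H^1(W;\Z_2)$ is assumed to vanish. We must allow arbitrary two-torsion, and for this we count reducible connections with signs, as Donaldson did in~\cite{Don87}.

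\section{Rational homology cobordisms and their metabolizers}\label{sec:cob}

Manifolds are smooth and oriented unless they are called topological. Floer homology is taken with rational coefficients. An L--space over $\Z$ or over $\Z_2$ is also an L--space over $\Q$, so our results apply to those definitions as well. A \emph{character} of a manifold is a homomorphism from its first homology to $U(1)$.

Let $W$ be a rational homology cobordism from $Y$ to $Y'$, and write $H = H_1(Y)$ and $H' = H_1(Y')$. These groups act freely and transitively on the $\Spinc$--structures of $Y$ and $Y'$. Let
$$\calm = \{(h,h') \in H \oplus H' \mid h \text{ and } h' \text{ have the same image in } H_1(W)\},$$
and let $\cals \subset \Spinc(Y) \times \Spinc(Y')$ be the set of pairs that extend over $W$. We use three standard facts. The subgroup $\calm$ is its own annihilator for the difference of the two linking forms. The set $\cals$ is a single orbit of $\calm$ and is invariant under conjugation. Finally, by~\cite{OS03},
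\begin{equation}\label{eq:d}
d(Y,\s) = d(Y',\s') \quad \text{for all } (\s,\s') \in \cals.
\end{equation}

Let $N$ be the kernel of $H \to H_1(W)$, so that $N = \{h \mid (h,0) \in \calm\}$. Since $\calm = \calm^\perp$, the projection of $\calm$ to $H$ is $N^\perp$. In particular $N \subset N^\perp$. We call $W$ \emph{faithful on $Y$} if $N = 0$. This is automatic when $H$ has prime order. No condition will ever be placed on $Y'$.

\begin{lemma}\label{lem:faithful}
Suppose that $W$ is faithful on $Y$. There are a subgroup $G \subset H'$ and a surjection $q \colon G \to H$ such that $\calm = \{(q(g),g) \mid g \in G\}$. Furthermore:
\begin{enumerate}
\item a character of $W$ that is trivial on $Y'$ is trivial on $Y$;
\item characters $\alpha$ of $Y$ and $\alpha'$ of $Y'$ have a common extension to $W$ if and only if $\alpha'|_G = \alpha \circ q$.
\end{enumerate}
\end{lemma}

\begin{proof}
Since $N = 0$, the group $\calm$ projects onto $H$ and injects into $H'$. This gives $G$ and $q$. It also shows that the image of $H'$ in $H_1(W)$ contains the image of $H$, which proves (1).

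The condition in (2) is clearly necessary. If it holds, then $\alpha'$ vanishes on $\ker q$, which is the kernel of $H' \to H_1(W)$. Hence $\alpha'$ descends to the image of $H'$, where it restricts to $\alpha$ on the image of $H$. It then extends to $H_1(W)$ because $U(1)$ is divisible.
\end{proof}

\section{Obstructions from $d$--invariants and torsion}\label{sec:obs}

For a rational homology sphere $Y$, consider three functions on $\Spinc(Y)$: the normalized correction term $\delta = d/2$, the Euler characteristic $e(Y,\s) = \chi(\HFr(Y,\s))$, and Turaev's torsion function $\tau$. Rustamov~\cite[Theorem 3.4]{Rus} proved that
\begin{equation}\label{eq:rus}
\tau(Y,\s) = \delta(Y,\s) - e(Y,\s) + \lambda(Y),
\end{equation}
where $\lambda$ is the Casson--Walker invariant. This is the Heegaard Floer counterpart of a theorem of Nicolaescu~\cite{Nic}. The functions $\delta$ and $e$ are invariant under conjugation, are additive under connected sum, and change sign with the orientation~\cite{OS03,OS04}. Set
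$$\omega(Y) = \max_\s e(Y,\s) - \min_\s e(Y,\s).$$
Every class in $\call$ is represented by a sum $L \cs Z$ of an L--space and an integer homology sphere. For such a sum $e$ is constant, so
\begin{equation}\label{eq:omega}
\omega(L \cs Z) = 0 \qquad \text{and} \qquad \omega(Y \cs L \cs Z) = \omega(Y).
\end{equation}

Given a function $f$ on $\Spinc(Y)$, a base point $\s$, and a character $\alpha$, write
$$\widehat f(\alpha) = \frac{1}{|H|}\sum_{h \in H} f(\s+h)\,\alpha(h).$$
Call $\alpha$ \emph{acyclic} if $H_*(Y;\C_\alpha) = 0$. An acyclic character is nontrivial. For nontrivial $\alpha$, the number $|H|\,\widehat\tau(\alpha)$ is the sign-refined Reidemeister torsion $\tau^\alpha(Y,\s)$; it is nonzero if and only if $\alpha$ is acyclic~\cite{Tur02}. Conventions differ by a universal sign and by conjugation, and neither will matter.

The next two theorems are proved in Appendices~\ref{app:sig} and~\ref{app:tor}. In both, $\sigma_\alpha(W)$ is the signature of the Hermitian intersection form on $H_2(W;\C_\alpha)$, and the order of $\alpha$ is arbitrary.

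\begin{theorem}\label{thm:sig}
Let $W$ be a rational homology cobordism from $Y$ to $Y'$ that is faithful on $Y$. If a character $\alpha$ of $W$ is acyclic on both $Y$ and $Y'$, then $\sigma_\alpha(W) = 0$.
\end{theorem}

\begin{theorem}\label{thm:tor}
Let $W$ be a rational homology cobordism from $Y$ to $Y'$, and let $(\s,\s') \in \cals$. If a character $\alpha$ of $W$ is acyclic on both $Y$ and $Y'$ and $\sigma_\alpha(W) = 0$, then $\tau^\alpha(Y',\s')/\tau^\alpha(Y,\s)$ is a positive real number.
\end{theorem}

We call a character $\alpha$ of $Y$ \emph{negative} if it is acyclic and $\widehat\delta(\alpha)/\widehat\tau(\alpha)$ is a negative real number. Neither this ratio nor $|\widehat\delta(\alpha)|$ depends on the base point. By \eqref{eq:rus}, an L--space has no negative characters.

\begin{theorem}\label{thm:obs}
If there is a rational homology cobordism from $Y$ to $Y'$ that is faithful on $Y$, then
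$$\omega(Y')^2 \ \ge\ 4 \sum_{\alpha \ \mathrm{negative}} \big|\widehat\delta(\alpha)\big|^2,$$
where the sum is over the negative characters of $Y$.
\end{theorem}

\begin{proof}
Choose base points $(\s,\s') \in \cals$, let $G$ and $q$ be as in Lemma~\ref{lem:faithful}, and denote the three functions for $Y'$ by $\delta'$, $e'$ and $\tau'$. Let $\alpha$ be a negative character of $Y$. For a function $f$ on $\Spinc(Y')$, orthogonality of characters gives
$$c_\alpha(f) := \frac{1}{|G|}\sum_{g \in G} f(\s'+g)\,\alpha(q(g)) = \sum_{\alpha'} \widehat f(\alpha'),$$
where $\alpha'$ runs over the characters of $Y'$ with $\alpha'|_G = \alpha \circ q$. All of these are nontrivial.

By \eqref{eq:d} we have $\delta'(\s'+g) = \delta(\s + q(g))$, and so $c_\alpha(\delta') = \widehat\delta(\alpha)$. Each pair $(\alpha,\alpha')$ extends over $W$ by Lemma~\ref{lem:faithful}. If $\alpha'$ is not acyclic, then $\widehat{\tau'}(\alpha') = 0$. If it is, then $\widehat{\tau'}(\alpha')$ is a positive multiple of $\widehat\tau(\alpha)$ by Theorems~\ref{thm:sig} and~\ref{thm:tor}. Thus $c_\alpha(\tau') = r\,\widehat\tau(\alpha)$ for some $r \ge 0$. Applying \eqref{eq:rus} to $Y'$ yields
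$$c_\alpha(e') = \widehat\delta(\alpha) - r\,\widehat\tau(\alpha).$$
Since $\alpha$ is negative, it follows that $|c_\alpha(e')| \ge |\widehat\delta(\alpha)|$.

The characters $\alpha \circ q$ of $G$ are distinct and nontrivial. By Bessel's inequality, the sum of the $|c_\alpha(e')|^2$ is at most the variance of $e'$ on $\s'+G$. That variance is at most $\omega(Y')^2/4$.
\end{proof}

\section{The manifolds $S^3_p(K)$ and their torsions}\label{sec:surgery}

Let $p$ be an odd prime. We identify $H_1(S^3_p(K))$ with $\Z_p$ by means of a meridian, and we take the spin structure as base point. The formula of Ni and Wu~\cite[Proposition 1.6]{NW} reads
\begin{equation}\label{eq:nw}
d(S^3_p(K),i) = \frac{p-1}{4} - \frac{i(p-i)}{p} - 2V_{\min(i,\,p-i)}(K), \qquad 0 \le i < p.
\end{equation}
The $V_i$ are nonnegative integers, they satisfy $V_i - 1 \le V_{i+1} \le V_i$, and they vanish for $i \ge g_4(K)$; see~\cite{Ras,HW}. For the left-handed trefoil, $V_i(T) = 0$ for all $i \ge 0$. The knot $D$ has genus one and Ozsv\'ath--Szab\'o tau invariant one~\cite{Liv04}. Hence $V_0(D) > 0$ by~\cite{HW}, and so $V_0(D) = 1$ and $V_i(D) = 0$ for $i \ge 1$. Some of these facts are usually stated over $\Z_2$, but their proofs apply over any field.

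Normalize the Alexander polynomial so that it is symmetric and $\Delta_K(1) = 1$, and define
$$\Psi_K(t) = 1 - (2 - t - t^{-1}) \sum_{|i| \le (p-1)/2} V_{|i|}(K)\, t^i.$$

\begin{lemma}\label{lem:fourier}
Let $\zeta \ne 1$ be a $p$--th root of unity, and let $\alpha$ be the character of $S^3_p(K)$ that sends the meridian to $\zeta$. Then
$$\widehat\delta(\alpha) = \frac{\Psi_K(\zeta)}{p\,|1-\zeta|^2} \qquad \text{and} \qquad \widehat\tau(\alpha) = \frac{\Delta_K(\zeta)}{p\,|1-\zeta|^2}.$$
Both are real and nonzero.
\end{lemma}

\begin{proof}
Regard $f(i) = -i(p-i)/2p$, for $0 \le i < p$, as a function on $\Z_p$. Its second difference $f(i+1) - 2f(i) + f(i-1)$ equals $1/p$ for $i \ne 0$ and $1/p - 1$ for $i = 0$. Hence $(\zeta + \zeta^{-1} - 2)\sum_i f(i)\zeta^i = -1$, and the first formula follows from \eqref{eq:nw}. In $\Z[\zeta]$, both $\Psi_K(\zeta)$ and $\Delta_K(\zeta)$ are real and congruent to $1$ modulo $1-\zeta$. In particular they are nonzero.

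The knot exterior has torsion $\Delta_K(\zeta)/(\zeta-1)$ and the surgery solid torus has torsion $1/(\zeta-1)$, each up to a factor $\pm\zeta^j$. Thus $p\,|1-\zeta|^2\,\widehat\tau(\alpha) = \pm\zeta^j\Delta_K(\zeta)$ for some $j$. By \eqref{eq:rus} and conjugation invariance, this number is real, so $\zeta^j = 1$. Since $e$ is integer valued, \eqref{eq:rus} also shows that it is congruent to $\Psi_K(\zeta)$ modulo $1-\zeta$. As $p$ is odd, the sign is $+$.
\end{proof}

\begin{corollary}\label{cor:sign}
If $S^3_p(K) \in \call$, then $\Psi_K(\zeta)\Delta_K(\zeta) > 0$ for every $p$--th root of unity $\zeta$.
\end{corollary}

\begin{proof}
Every rational homology cobordism from $S^3_p(K)$ is faithful on it. By Theorem~\ref{thm:obs} and \eqref{eq:omega}, there are no negative characters. Now apply Lemma~\ref{lem:fourier}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:surgery}]
Suppose that $S^3_p(K) \in \call$. The Fox--Milnor factorization of $\Delta_K$ shows that $\Delta_K \ge 0$ on the unit circle. By Corollary~\ref{cor:sign}, the values of $\Psi_K$ at the $p$--th roots of unity are therefore positive. Their product is an integer, so it is at least $1$. Their average is $1 - 2(V_0 - V_1)$, which is at most $1$.

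By the inequality of arithmetic and geometric means, all these values equal $1$. Thus $\sum V_{|i|}\zeta^i = 0$ for each $p$--th root of unity $\zeta \ne 1$, and so $V_0 = V_1 = \cdots = V_{(p-1)/2}$. The last term vanishes because $(p-1)/2 \ge g_4(K)$. This contradicts $V_0 > 0$.
\end{proof}

\section{Connected sums; the proofs of Theorems~\ref{thm:main} and~\ref{thm:rank}}

In this section $K$ is either $T$ or $D$. The primes $p$ are odd, and they are at least $13$ when $K = D$. Let
$$Y = \mathop{\#}_p \, n_p S^3_p(K),$$
where the integers $n_p$ are almost all zero and a negative coefficient indicates reversed orientation. Let $\s_0$ be the spin structure on $Y$.

\begin{lemma}\label{lem:sum}
Every rational homology cobordism from $Y$ is faithful on $Y$.
\end{lemma}

\begin{proof}
Suppose that the kernel $N$ contains an element $h$ of prime order $p$. The $\Spinc$--structures on $Y$ that extend over the cobordism form an orbit of $N^\perp$ that is invariant under conjugation. Since $|H|$ is odd, this orbit contains $\s_0$. Choose $\s'$ with $(\s_0,\s') \in \cals$. Then $(\s_0 + kh,\s') \in \cals$ for all $k$, and \eqref{eq:d} gives
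$$\sum_{k=1}^{p-1}\big(d(Y,\s_0+kh) - d(Y,\s_0)\big) = 0.$$

The nonzero coordinates of $h$ lie in copies of $S^3_p(K)$, all of which have the same orientation. By additivity and \eqref{eq:nw}, each nonzero coordinate contributes to this sum, with a common sign, the amount
$$\sum_{i=1}^{p-1}\Big(2V_0(K) - \frac{i(p-i)}{p}\Big) = \frac{(p-1)\big(12V_0(K) - p - 1\big)}{6}.$$
This is negative in both of our cases, a contradiction.
\end{proof}

\begin{theorem}\label{thm:bound}
If $Y'$ and $Y$ represent the same element of $\Theta_\Q/\call$, then
$$\omega(Y')^2 \ \ge\ \frac14 \sum_p \frac{|n_p|}{p^2}.$$
\end{theorem}

\begin{proof}
By \eqref{eq:omega}, we may assume that $Y'$ is rationally homology cobordant to $Y$. For each $p$, let $\zeta$ be a $p$--th root of unity closest to $-1$, so that $3 \le |1-\zeta|^2 \le 4$. We have
$$\Psi_T(\zeta) = \Delta_D(\zeta) = 1 \qquad \text{and} \qquad \Delta_T(\zeta) = \Psi_D(\zeta) = 1 - |1-\zeta|^2 \le -2.$$
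By Lemma~\ref{lem:fourier}, the corresponding character of $S^3_p(K)$ is negative and satisfies $|\widehat\delta| \ge 1/4p$.

Place this character on one summand of $Y$ and extend it trivially over the others. Since $\delta$ and $e$ are additive, $\widehat\delta$ and $\widehat\tau$ are unchanged, except that both change sign if the summand has reversed orientation. We obtain $|n_p|$ distinct negative characters of $Y$ for each $p$. The result follows from Lemma~\ref{lem:sum} and Theorem~\ref{thm:obs}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $Y \in \call$, then Theorem~\ref{thm:bound} applies with $Y' = S^3$ and shows that every $n_p$ is zero. The manifolds $X_p$ and $S^3_p(D)$ agree modulo $\call$, so both families are linearly independent.

Since $\Delta_D = 1$, the knot $D$ is topologically slice~\cite{FQ}. Hence $S^3_p(D)$ is topologically homology cobordant to $S^3_p(U)$, and $X_p$ bounds a topological rational ball.
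\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:rank}]
Theorem~\ref{thm:bound} gives $\omega(Y') \ge \sqrt n/26$. For some $\s$ we therefore have $\dim \HFr(Y',\s) \ge |e(Y',\s)| \ge \sqrt n/52$.
\end{proof}

\subsection{Integer homology spheres} Our obstruction requires a nontrivial character. It therefore says nothing about the restriction of Question~\ref{question} to classes that contain an integer homology sphere.

\appendix

\section{Vanishing of the twisted signature}\label{app:sig}

Here we prove Theorem~\ref{thm:sig}. The analysis that we need is the standard theory of instantons with nondegenerate flat limits; see~\cite[Chapters 3--5]{Don02}, \cite{MMR}, and the summary in~\cite[Section 2]{HK}.

Let $b^j = \dim H^j(W;\C_\alpha)$. The boundary is acyclic, so the intersection form is nonsingular, $b^0 = b^4 = 0$, and $b^1 = b^3$. Since $\chi(W) = 0$, we have $b^+ + b^- = 2b^1$. Put
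$$k = b^1 - b^+ = -\sigma_\alpha(W)/2.$$
Suppose that $\sigma_\alpha(W) \ne 0$. Reversing the orientation of $W$ does not affect the hypotheses, so we may assume that $k > 0$.

\subsection*{The moduli space} Attach cylindrical ends to $W$. For a character $\beta$, let $L_\beta$ denote the associated flat line bundle. Let $E = L_\alpha \oplus \C$, with its flat connection $A_0$, so that $\mathfrak{su}(E) = \R \oplus L_\alpha$. The two limits of $A_0$ are nondegenerate, because $Y$ and $Y'$ are rational homology spheres on which $\alpha$ is acyclic. Their stabilizers $\Gamma$ and $\Gamma'$ in the determinant one gauge group are the circles of diagonal matrices.

Fix a small exponential weight $\kappa > 0$. Let $\cala$ be the space of connections $A_0 + a$, where $a$ is an $\mathfrak{su}(E)$--valued one-form of class $L^2_{3,\kappa}$. Let $\calg$ be the group of determinant one gauge transformations $g$ with $\nabla_{A_0} g \in L^2_{3,\kappa}$. Each such $g$ has limits in $\Gamma$ and $\Gamma'$. The subgroup $\calg_0$ of elements with limit $1$ in $\Gamma$ acts freely, and $\calb = \cala/\calg_0$ is a connected Hilbert manifold. The circle $\T = \Gamma/\{\pm1\}$ acts on $\calb$, and its fixed points are the reducible connections.

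The map $A \mapsto F_A^+$ defines a $\T$--equivariant Fredholm section $\phi$ of a Hilbert bundle over $\calb$. Let $\calz$ be its zero set. Stokes' theorem gives $\int \operatorname{tr}(F_A \wedge F_A) = 0$ for all $A \in \cala$, so every point of $\calz$ is flat. At zero energy neither bubbling nor breaking can occur, and hence $\calz$ is compact.

\subsection*{The fixed points} A fixed point in $\calz$ is a flat connection $L_\beta \oplus L_\gamma$ with $\beta\gamma = \alpha$, where the summands are ordered so that $\gamma$ is trivial on $Y$. On $Y'$, one of $\beta$ and $\gamma$ is trivial. If $\beta$ were trivial on $Y'$, it would be trivial on $Y$ by Lemma~\ref{lem:faithful}(1). But $\beta$ agrees with $\alpha$ on $Y$, and $\alpha$ is nontrivial there. We conclude that \emph{$\gamma$ is trivial on both ends}. There are finitely many fixed points in $\calz$, and $A_0$ is one of them.

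At such a point $\mathfrak{su}(E) = \R \oplus L_{\beta\bar\gamma}$, and the linearization of $\phi$ splits accordingly.
\begin{itemize}
\item The group $\T$ acts trivially on the real part. This part is surjective because $b^+(W) = 0$. It is injective because a decaying form $a$ with $d^+a = 0$ is closed, hence equal to $df$ for a function $f$, and $f$ can be normalized to tend to $0$ on the end $Y$.
\item The group $\T$ acts with weight one on the complex part. By~\cite[Proposition 4.9]{APS}, its kernel is $H^1(W;\C_{\beta\bar\gamma})$ and its cokernel is a maximal positive subspace of $H^2(W;\C_{\beta\bar\gamma})$.
\end{itemize}
At $A_0$ the complex part has complex index $k$. Thus $\phi$ has index $2k$, and the complex part has index $k$ at every fixed point in $\calz$.

\subsection*{Orientations} We claim that the determinant line of $\phi$ can be oriented along $\calz$ so that the orientation at every fixed point is the complex one.

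We use two results of Donaldson~\cite[Corollary 3.22 and Proposition 3.25]{Don87} about a $U(2)$--bundle on a closed oriented four-manifold. First, the determinant line of the operators $d_A^* \oplus d_A^+$ is orientable over the space of gauge equivalence classes of connections. Second, a splitting of the bundle as $L_1 \oplus L_2$ orients this line, by means of a fixed orientation for the real part and the complex orientation for the part with coefficients in ${\rm Hom}(L_2,L_1)$. The orientations given by splittings $L \oplus \C$ and $(L \otimes \Lambda^{-1}) \oplus \Lambda$ differ by $(-1)^{c_1(\Lambda)^2}$.

Since $\Omega_3(\C P^\infty) = 0$, we can cap off the two ends of $W$ with compact oriented four-manifolds over which $L_\alpha$ extends. This gives a closed manifold $X$ with a line bundle $L$. Fix diagonal connections on $L \oplus \C$ over the caps that agree with the limits of $A_0$ near the boundary.

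Let $\widetilde\calz \to \calz$ be the principal $\Gamma'$--bundle obtained by dividing only by gauge transformations with limit $1$ at both ends. It is compact. Gluing its members to the fixed connections on the caps, along long necks, gives a family of connections on $X$. The gluing theorem for indices~\cite[Section 5.4]{Don02} identifies the determinant line of $\phi$ over $\widetilde\calz$ with that of the glued family, up to tensoring with a fixed line. Donaldson's first result therefore orients it. The orientation descends to $\calz$ because $\Gamma'$ is connected.

At a fixed point, the gluing identification is the product of a real part, which is the same for all fixed points, and a complex linear part. Since $\gamma$ is trivial on both ends, $L_\gamma$ extends trivially over the caps to a flat bundle $\Lambda$ on $X$. The glued connection then splits as $(L \otimes \Lambda^{-1}) \oplus \Lambda$. The class $c_1(\Lambda)$ is torsion, so its square is zero. Donaldson's second result now proves the claim.

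\subsection*{Localization} Since $\calz$ is compact, there are an oriented finite-dimensional representation $V$ of $\T$ and an equivariant family of linear maps $\Phi_A$, from $V$ to the fibers of the Hilbert bundle, that surject onto the cokernels of the linearization along $\calz$. Near $\calz \times 0$, the set
$$Q = \{(A,v) \in \calb \times V \mid \phi(A) + \Phi_A(v) = 0\}$$
is an oriented $\T$--manifold of dimension $\dim V + 2k$. The projection $Q \to V$ has zero set $\calz$.

After shrinking $Q$, an equivariant Thom form of $V$ with small support pulls back to a compactly supported closed equivariant form on $Q$. It has degree $\dim V$, which is less than $\dim Q$, so its integral is zero.

We compute the same integral by localization~\cite{AB}. Write $H^*_\T({\rm pt};\R) = \R[u]$. The real part of the linearization is an isomorphism at each fixed point of $\calz$, so these points are transverse zeros of $Q^\T \to V^\T$. At each of them there is an exact sequence of representations
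$$0 \to \ker d\phi \to TQ \to V \to \operatorname{coker} d\phi \to 0.$$
The point therefore contributes the Euler class of the cokernel divided by that of the kernel. By our choice of orientation, this is $+u^{-k}$. The integral is thus a positive multiple of $u^{-k}$. This contradiction proves Theorem~\ref{thm:sig}. \qed

\section{The sign of the torsion}\label{app:tor}

Here we prove Theorem~\ref{thm:tor}. Changing $(\s,\s')$ by an element of $\calm$ multiplies the two torsions by the same number, so it suffices to treat one pair in $\cals$.

\subsection*{Euler structures} We recall Turaev's theory~\cite{Tur90} in its Morse theoretic form~\cite{HL,Mas}. A $\Spinc$--structure on a three-manifold is represented by a nowhere zero vector field $w$. Given a Morse function $g$, the zeros of a generic homotopy from $\nabla g$ to $w$ trace out a one-chain whose boundary is the signed sum of the critical points. Lifts of the critical points to the maximal abelian cover are \emph{adapted to $w$} if this chain has a lift whose boundary is their signed sum. The torsion of the $\Spinc$--structure is computed from the Morse complex with such a basis.

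Similarly, let $F$ and $F'$ be Morse functions on $W$ whose gradients point outward along $\partial W$, and choose lifts of their critical points. Suppose that the one-chain traced out by a homotopy from $\nabla F$ to $\nabla F'$, fixed on the boundary, has a lift bounding the difference of the two signed sums. Then the two bases determine the same Euler structure. In that case the chain equivalence between the two Morse complexes over $\Z[H_1(W)]$, induced by the identity of $W$, has determinant $\pm1$.

\subsection*{Choice of bases} The manifold $W$ is $\Spinc$ and has the homotopy type of a three-complex, so it has an almost complex structure $J$. Choose a Morse function $f \colon W \to [0,1]$, with $f^{-1}(0) = Y$ and $f^{-1}(1) = Y'$, having no critical points of index $0$ or $4$. Choose a generic metric, take $J$ to be orthogonal, and let $v = \nabla f$. The field $Jv$ is tangent to $Y$ and $Y'$. It represents there the restrictions $\s$ and $\s'$ of the $\Spinc$--structure of $J$.

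Let $g$ and $g'$ be Morse functions on $Y$ and $Y'$. Define $F$ by modifying $f$ in a collar of $Y$ so that its gradient there has the form $\cos\theta\, v + \sin\theta\, \nabla g$, up to positive rescaling of the two terms. Here $\theta$ decreases from $\pi$ on $Y$ to $0$ outside the collar. In the same way, define $F'$ by modifying $-f$ in a collar of $Y'$, with gradient $\cos\theta'\, v + \sin\theta'\, \nabla g'$. Here $\theta'$ is $0$ on $Y'$ and $\pi$ outside the collar. The Morse complexes $B$ and $B'$ of $F$ and $F'$ over $\Z[H_1(W)]$ fit into exact sequences
$$0 \to P \to B \to C \to 0, \qquad 0 \to P' \to B' \to C' \to 0,$$
where $P$, $P'$, $C$ and $C'$ are the Morse complexes of $g$, $g'$, $f$ and $-f$.

Choose lifts of the critical points of $g$ and $g'$ that are adapted to $Jv$. Lift each critical point of $f$ arbitrarily, and use the same lift in $C$ and $C'$. Now deform $\nabla F$ to $\nabla F'$ in three steps.
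\begin{enumerate}
\item In the collar of $Y$, deform $\nabla g$ to $Jv$. The result is the field $e^{\theta J}v$.
\item Deform $\theta$ linearly to $\theta'$. These two functions have the same boundary values.
\item In the collar of $Y'$, deform $Jv$ to $\nabla g'$.
\end{enumerate}
The critical points of $f$ remain stationary zeros throughout. The second step has no other zeros. In the first and third steps, the other zeros trace out the chains that define the adapted lifts. Hence the equivalence $B \to B'$ has determinant $\pm1$.

\subsection*{Determinant lines} We use the determinant lines of Knudsen and Mumford~\cite{KM}. They are compatible with short exact sequences, with quasi-isomorphisms, and with change of rings. All our complexes have Euler characteristic zero. The bases give generators $x$, $x'$, $c$ and $c'$ of the determinant lines of $P$, $P'$, $C$ and $C'$. We have just shown that the isomorphism
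\begin{equation}\label{eq:det}
\det P \otimes \det C \cong \det P' \otimes \det C' \quad \text{carries} \quad x \otimes c \quad \text{to} \quad \epsilon\, x' \otimes c',
\end{equation}
where $\epsilon = \pm1$. The sign $\epsilon$ is defined over $\Z[H_1(W)]$, so it is the same for all characters.

A superscript will denote the specialization of a complex at a character. The determinant line of an acyclic complex $K$ over $\C$ is canonically $\C$, and the generator given by a basis becomes the torsion $[K]$. Choose the signs of $x$ and $x'$ so that, at the trivial character, they are positive multiples of $[{\rm pt}] \otimes [Y]^{-1}$ and $[{\rm pt}] \otimes [Y']^{-1}$. With this normalization $[P^\alpha]$ and $[P'^\alpha]$ are the sign-refined torsions of $(Y,\s)$ and $(Y',\s')$, up to universal conventions that do not affect the positivity of their ratio; compare~\cite{FT}.

The complex $C'^\alpha$ is the conjugate dual of $C^\alpha$, with degree $j$ paired with degree $4-j$. The two bases are dual, up to signs that do not depend on $\alpha$. Consider any differential on the based graded vector space underlying $C^\alpha$, and call the resulting complex $K$. Let $K'$ be the corresponding dual complex. For a quasi-isomorphism $\psi \colon K \to K'$, define $r(K,\psi) \in \C^*$ by
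$$(\det\psi)(c) = r(K,\psi)\,c'.$$
If $K$ is acyclic, duality for torsions gives $[K'] = \eta\,\overline{[K]}{}^{\,-1}$, where the sign $\eta$ does not depend on the differential. In that case
\begin{equation}\label{eq:r}
r(K,\psi) = [K]/[K'] = \eta\,\big|[K]\big|^2.
\end{equation}

At the trivial character, $C$ and $C'$ become acyclic, and $[Y]$ and $[Y']$ are equal in $H_3(W)$. So \eqref{eq:det} and \eqref{eq:r} show that $\epsilon = \eta$.

At the given character $\alpha$, it is $P$ and $P'$ that become acyclic. The equivalence $B^\alpha \to B'^\alpha$ then induces a quasi-isomorphism $\psi \colon C^\alpha \to C'^\alpha$, and \eqref{eq:det} gives
$$[P'^\alpha]/[P^\alpha] = \epsilon\, r(C^\alpha,\psi).$$
It remains to prove that $\eta\, r(C^\alpha,\psi)$ is positive.

\subsection*{Removing the homology} Write $C^\alpha$ as the direct sum of an acyclic complex and its homology $\calh = \calh_1 \oplus \calh_2 \oplus \calh_3$. After a chain homotopy, $\psi$ is zero on the acyclic summand and is given on $\calh$ by the intersection pairing of $W$. This pairing is nonsingular and graded Hermitian. The spaces $\calh_1$, $\calh_2$ and $\calh_3$ have dimensions $b^1$, $2b^1$ and $b^1$.

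Since $\sigma_\alpha(W) = 0$, there is an isomorphism $\vartheta$ from $\calh_3$ onto a Lagrangian subspace of $\calh_2$. Define $\vartheta \colon \calh_2 \to \calh_1$ to be its adjoint, with the sign dictated by the Leibniz rule for the pairing. Then $\vartheta^2 = 0$, and $(\calh,\vartheta)$ is acyclic. The condition that $\psi$ be a chain map for $\vartheta$ consists of two equations, in bidegrees $(3,2)$ and $(2,3)$. One holds by construction, and the other is equivalent to it by the symmetry of the pairing.

For real $z$, let $K_z$ be the complex obtained from $C^\alpha$ by adding $z\vartheta$ to the differential. Then $\psi \colon K_z \to K_z'$ is a quasi-isomorphism for every $z$, and so $r(K_z,\psi)$ is a continuous and nowhere zero function of $z$. For $z \ne 0$ the complex $K_z$ is acyclic, and $\eta\, r(K_z,\psi) > 0$ by \eqref{eq:r}. The same therefore holds at $z = 0$. This proves Theorem~\ref{thm:tor}. \qed

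\end{document}
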